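\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\CG}{\mathrm{CG}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\Weld}{\mathrm{Weld}}
\newcommand{\cM}{\mathcal M}
\newcommand{\rd}{\mathrm d}
\newcommand{\ar}[2]{\bigl[\begin{smallmatrix}#1\\#2\end{smallmatrix}\bigr]}

\begin{document}

\title[The Ising crossing formula with free boundary conditions]{The crossing formula for the critical Ising model with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the scaling limit of the probability that plus spins cross a topological rectangle in the critical Ising model with free boundary conditions. This probability was measured by Langlands, Lewis and Saint-Aubin (2000). Benoist, Duminil-Copin and Hongler (2016) proved that it is conformally invariant and left its value open. The answer is an explicit combination of an elliptic integral and a triple integral. The proof adapts to rectangles an idea of Ang, Remy and Sun: the boundary lengths of a Liouville quantum gravity surface determine the law of its conformal modulus. We prove such a statement for the cross-ratio of a rectangle. Conformal welding then shows that the crossing event and the explicit function give the same boundary lengths.
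\end{abstract}

\maketitle

\section{Introduction}

Crossing probabilities are among the simplest observables that display the conformal invariance of a critical lattice model. For percolation their limit is Cardy's formula \cite{Car}, proved by Smirnov \cite{Smi}. For Ising spins with alternating plus and minus boundary conditions, the formula was predicted in \cite{BBK} and proved in \cite{Izy,PW}. In both cases an interface exploration reduces the problem to a differential equation in the cross-ratio.

The direct Ising analog of Cardy's problem has free boundary conditions, so that the corners of the rectangle do not affect the measure. Langlands, Lewis and Saint-Aubin \cite{LLS} studied it numerically. Lapalme and Saint-Aubin \cite{LS} proposed, on heuristic grounds, a differential equation of order six, and chose a solution by fitting three parameters to simulations. Building on \cite{HK}, Benoist, Duminil-Copin and Hongler \cite{BDH} proved that the limit exists and is a hitting probability for $\SLE_3(-\frac32;-\frac32)$. Since this curve carries two moving force points, It\^o calculus gives an equation in three cross-ratios. To our knowledge no formula for the limit has been obtained. We derive one in this paper.

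Our method comes from the work of Ang, Remy and Sun \cite{ARS}. They showed that if a random annulus in Liouville quantum gravity (LQG) carries a Liouville field given its modulus, then the joint law of its two boundary lengths determines the law of the modulus. This Knizhnik--Polyakov--Zamolodchikov (KPZ) relation turns a hard Euclidean computation into an easier one about lengths. It has produced annulus formulae for percolation \cite{SXZ} and Brownian motion \cite{CFSX}. Cai, Jin, Sun and Wu \cite{CJSW} recently gave a version for disk two-point functions, in terms of conformal blocks. We use a version for rectangles, in which two opposite sides play the role of the two boundary circles.

We state the crossing formula in Section~\ref{s:formula} and the KPZ relation in Section~\ref{s:kpz}. Section~\ref{s:outlook} lists some remaining questions.

\medskip\noindent\textbf{Notation for the cross-ratio.} A \emph{rectangle} $(\Omega;a,b,c,d)$ is a Jordan domain with four boundary points in cyclic order. We do not distinguish a marked surface from its mirror image. Every rectangle is then conformally equivalent to $(\HH;0,x,1,\infty)$ for a unique $x\in(0,1)$, its \emph{cross-ratio}.

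\subsection{The crossing formula}\label{s:formula}
Consider the critical Ising model with free boundary conditions on the approximation of $\Omega$ by $\delta\mathbb Z^2$. By \cite[Section 1.2]{BDH}, the probability that a path of plus spins joins $[ab]$ to $[cd]$ converges as $\delta\to0$ to
\begin{equation}\label{e:BDH}
\Pi(x)=\mathbb P\bigl[\SLE_3(-\tfrac32;-\tfrac32)\text{ from $a$ to $c$ hits $[cd]$ before $[bc]$}\bigr].
\end{equation}
The force points are immediately to the left and right of $a$. Define
\begin{align}
F_1(x)&=(x(1-x))^{1/6}\,{}_2F_1(\tfrac12,\tfrac12;1;x),\label{e:F1}\\
F_2(x)&=\frac1{\pi^2}\int_0^x (z(1-z))^{2/3}\iint_{[0,1]^2}|t_1-t_2|^{3/2}\prod_{j=1}^2\frac{\rd t_j}{(1-zt_j)^2\sqrt{t_j(1-t_j)}}\;\rd z.\label{e:F2}
\end{align}

\begin{theorem}\label{t:main}
For every $x\in(0,1)$,
\[
\Pi(x)=\frac{6F_1(x)+F_2(x)}{F_2(1)}.
\]
\end{theorem}

Numerically $F_2(1)\approx11.443$, so $\Pi(x)\approx0.5243\,x^{1/6}$ for small $x$. The formula agrees with the simulations in \cite[Table 3]{LS}, whose stated accuracy is $4\times10^{-4}$:
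\[
\begin{array}{l|cccc}
\text{height/width}&0.1443&0.4330&0.6662&0.8660\\\hline
\text{Theorem~\ref{t:main}}&0.0221&0.2484&0.3798&0.4580\\
\text{simulation}&0.02215&0.2483&0.3797&0.4580
\end{array}
\]

\subsection{A KPZ relation for rectangles}\label{s:kpz}
Throughout the paper $\gamma=\sqrt3$ and $\kappa=3$. Let $\QD_n$ be the infinite law of the quantum disk with $n$ quantum typical boundary points in cyclic order. For a sample of $\QD_4$ with marked points $a,b,c,d$, let $X$ be the cross-ratio and let $L,L'$ be the quantum lengths of $[ab]$ and $[cd]$. For a measurable function $f$ on $(0,1)$ and $|s|<\frac16$, set
\begin{equation}\label{e:bracket}
\langle f\rangle(s)=\QD_4\bigl[f(X)\,L^{s-5/6}(L')^{-s-5/6};\ 1\le L'\le e\bigr].
\end{equation}
This depends only on the law of $(L,L')$ under $f(X)\QD_4$.

On the Euclidean side, let $\SLE^{c,d}$ be the law of $\SLE_3(1)$ in $\HH$ from $c$ to $d$, with force point at $c^+$. Define a measure on arcs by
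\[
\nu=\iint_{c<d}(d-c)^{-2}\,\SLE^{c,d}\,\rd c\,\rd d .
\]
For $b<0<a$, let $\nu_{a,b}$ be its restriction to $b<c<0<d<a$. For such an arc $\eta$, let $X$ be the cross-ratio of the unbounded component of $\HH\setminus\eta$ with corners $a,b,c,d$. Let $\Psi_\eta$ map the bounded component conformally to $\R\times(0,\pi)$, sending $(c,0,d)$ to $(-\infty,0,+\infty)$. Put $r=\Psi_\eta'(0)$.

\begin{theorem}\label{t:kpz}
\emph{(i)} For $b<0<a$ and $s\in(0,\frac16)$ there is $C=C(a,b,s)\in(0,\infty)$ such that for every measurable $f\ge0$,
\begin{equation}\label{e:kpz}
\nu_{a,b}\bigl[f(X)\,r^{(36s^2-1)/48}\bigr]=C\,\langle f\rangle(s).
\end{equation}
\emph{(ii)} If $\langle|f|\rangle(s)<\infty$ and $\langle f\rangle(s)=0$ for all $s\in(0,\frac16)$, then $f=0$ almost everywhere.
\end{theorem}

For the annulus, the corresponding map is a Laplace transform in the modulus and can be inverted directly \cite{ARS}. We have no such inversion for rectangles, so we argue by comparison, in two steps.
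\begin{enumerate}
\item We compute $\langle1-\Pi\rangle$ by cutting a quantum disk along the curve in \eqref{e:BDH}. The quantum lengths along this curve are described by stable subordinators.
\item We compute the transforms of $F_1(1-x)$ and $F_2(1-x)$. These are Coulomb gas integrals in the sense of Dotsenko and Fateev \cite{DF}. Welding a quantum disk to a side of a polygon transfers charge between two vertices, and a few such moves relate the two integrals to $\QD_3$ and $\QD_4$.
\end{enumerate}
The first transform turns out to be a linear combination of the other two.

Several ingredients have precedents. Part (i) follows the welding approach to conformal derivatives of \cite{AHS2}. The infinitesimal restriction argument for part (ii) is in the spirit of \cite{CP,BJ}. Stable processes were used to study CLE percolation interfaces in \cite{MSW}. Coulomb gas partition functions were obtained from welding in \cite{SY}.

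\subsection{Perspectives and outlook}\label{s:outlook}
\begin{enumerate}
\item The exponents $\frac16$ and $\frac53$ of $F_1$ and $F_2$ at $0$ are among those of the equation proposed in \cite{LS}, and $F_2$ is a screening integral of the kind suggested there. We neither use nor verify that equation.
\item The papers \cite{LLS,LS} also measure the probability of simultaneous horizontal and vertical crossings. We expect our method to apply, with longer Coulomb gas integrals.
\item Step (1) should extend to Potts spin clusters. Step (2) uses arithmetic special to $\kappa=3$. For general $\kappa$ an inversion through conformal blocks, as in \cite{CJSW}, may be needed.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{s:prelim} collects the input from LQG. Section~\ref{s:proofkpz} proves Theorem~\ref{t:kpz}. Sections~\ref{s:cross} and~\ref{s:cg} carry out the two steps above, and Section~\ref{s:end} proves Theorem~\ref{t:main}. Appendix~\ref{s:app} contains two changes of measure for SLE.

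\section{Quantum polygons and their boundary lengths}\label{s:prelim}

We use probabilistic language for infinite measures. The symbol $\doteq$ denotes equality up to a factor in $(0,\infty)$ that does not depend on the displayed variables. In particular the factor does not depend on $s$ or $p$.

\subsection{Liouville fields and quantum polygons}
Let $Q=\frac\gamma2+\frac2\gamma$ and $\Delta_\beta=\frac\beta2(Q-\frac\beta2)$. Let $\LF^{(\beta_i,x_i)_i}$ be the Liouville field on $\HH$ with boundary insertions $\beta_i<Q$ at the points $x_i$, as in \cite[Section 2]{AHS2}. It is M\"obius covariant with weights $\Delta_{\beta_i}$, and an insertion with $\beta_i=0$ has no effect. A \emph{typical} point is one sampled from the unnormalized quantum length measure. Adding a typical point amounts to adding a $\gamma$-insertion at a point sampled from Lebesgue measure.

Let $n\ge3$ and let $Z\ge0$ be a function of $n$ cyclically ordered boundary points, with
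\[
Z(x)=\prod_i|\varphi'(x_i)|^{1-\Delta_{\beta_i}}\,Z(\varphi(x))\qquad\text{for all M\"obius maps $\varphi$ of $\HH$.}
\]
Then $Z(x)\LF^{(\beta_i,x_i)_i}\prod_i\rd x_i$ is M\"obius invariant. Its quotient by the M\"obius group is a measure on quantum surfaces with $n$ marked points, which we call the \emph{quantum polygon} with partition function $Z$. Up to a constant, it is obtained by fixing any three of the points and integrating over the others. For $Z=1$ and all $\beta_i=\gamma$ it is a multiple of $\QD_n$.

Let $\cM(W)$ be the two-pointed quantum disk of weight $W>0$, and $\QT(W_1,W_2,W_3)$ the quantum triangle. We recall the following from \cite{AHS1,AHS2,ASY}.
\begin{itemize}
\item For $W<\frac32$, a sample of $\cM(W)$ is a chain of beads. The beads form a Poisson point process with intensity $\cM(3-W)$, run for a time sampled from a multiple of Lebesgue measure.
\item If all $W_i>\frac32$, then $\QT(W_1,W_2,W_3)$ is a multiple of the quantum polygon with three insertions $\beta_i=(5-W_i)/\sqrt3$. A vertex with $W_i<\frac32$ is obtained from a vertex of weight $3-W_i$ by attaching an independent sample of $\cM(W_i)$. The triangle without these chains is the \emph{core}.
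\item For $W\ne\frac32$, adding a typical point on one side of $\cM(W)$ gives a multiple of $\QT(W,W,2)$. Also $\cM(2)=\QD_2$.
\item The two boundary lengths of $\cM(W)$ have a symmetric density $k_W(\ell,t)$, homogeneous of degree $-1-\frac{2W}3$, and
\begin{equation}\label{e:lengths}
k_2(\ell,t)\doteq(\ell+t)^{-7/3},\qquad k_{3/2}(\ell,t)\doteq\frac{(\ell t)^{1/3}}{(\ell^{4/3}+t^{4/3})^2}.
\end{equation}
For $W<\frac32$, the length of one side has law $\doteq t^{-2W/3}\rd t$.
\item If all $W_i>\frac32$ and $\sum W_i<8$, each side length of $\QT(W_1,W_2,W_3)$ has law
\begin{equation}\label{e:side}
C\,\ell^{(5-\sum W_i)/3}\,\rd\ell,\qquad C\in(0,\infty).
\end{equation}
Here $C$ depends on the weights and on the side. It is a multiple of a negative moment of Gaussian multiplicative chaos.
\end{itemize}

\subsection{Input on conformal welding}
Let $\SLE(\rho_-;\rho_+,\rho_1)$ denote $\SLE_3$ in $\HH$ from $0$ to $\infty$ with force points at $0^-,0^+,1$. For such a curve, let $D$ be the component of its complement that has $1$ on its boundary. Let $\psi:D\to\HH$ be the conformal map that fixes $1$ and sends the first and last points of $\partial D$ visited by the curve to $0$ and $\infty$. The notation $\Weld$ includes integration over the length of the interface.

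\begin{theorem}[{\cite[Theorem 2.2]{AHS1}}]\label{t:AHS}
For $W,W'>0$, the measure $\Weld(\cM(W),\cM(W'))$ is a multiple of $\cM(W+W')$ decorated by an independent $\SLE(W-2;W'-2)$. If $W+W'<\frac32$, an independent curve is drawn in each bead.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{ASY}}]\label{t:ASY}
Let $W,W_1,W_2,W_3>0$. Weld $\cM(W)$ to the side of $\QT(W_1,W_2,W_3)$ between the first two vertices. The result is a multiple of $\QT(W+W_1,W+W_2,W_3)$ decorated by an independent curve. If $W+W_1,W+W_2>\frac32$ and the vertices of the core are placed at $\infty,0,1$, the law of the curve is
\[
\psi'(1)^\alpha\,\SLE(W-2;W_2-2,W_1-W_2),\qquad\alpha=\tfrac1{12}(W_3+W_2-W_1-2)(W_3+W_1-W_2-1).
\]
Whenever $W_1+2=W_2+W_3$, the law of the curve is a probability measure.
\end{theorem}

We also use the reweighting argument from the proof of \cite[Proposition 4.5]{AHS2}. Suppose a Liouville field, independent of the curve, has a $\gamma$-insertion at an interior point $x$ of $\partial D\cap\R$. Let $Y$ be the field of $D$ in the coordinate $\psi$, and $Y_\epsilon$ its semicircle average. Weight by $\epsilon^{(\beta^2-\gamma^2)/4}e^{(\beta-\gamma)Y_\epsilon(\psi(x))/2}$ and let $\epsilon\to0$. By Girsanov's theorem, the insertion becomes $\beta$ in both coordinates, and the law of the curve is multiplied by
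\begin{equation}\label{e:girsanov}
\psi'(x)^{(\beta^2-\gamma^2)/4-Q(\beta-\gamma)/2}=\psi'(x)^{1-\Delta_\beta}.
\end{equation}

\subsection{Mellin transforms of boundary lengths}
Write $\sigma(u)=\sin(\pi u/8)$. An expression such as $\Gamma(u\pm s)$ or $\sigma(u\pm6s)$ stands for the product over both signs. Put $D_+=\cos\frac{3\pi s}2+\frac1{\sqrt2}$ and $D_-=\cos\frac{3\pi s}2-\frac1{\sqrt2}$. Then
\begin{equation}\label{e:trig}
\sigma(3\pm6s)=\frac{D_+}2,\quad\sigma(1\pm6s)=\frac{D_-}2,\quad\sin\pi(\tfrac16\pm s)=\frac{D_+D_-}{2\cos\pi s},\quad\Gamma(\tfrac12\pm s)=\frac\pi{\cos\pi s}.
\end{equation}
Define $m_W(p)$ by $\int_0^\infty\ell^pk_W(\ell,t)\,\rd\ell=m_W(p)\,t^{p-2W/3}$.

\begin{lemma}\label{l:m}
For $W\in\{\frac12,1,\dots,3\}$, the quantity $m_W(p)$ is finite when $\frac{2W-7}3<p<\frac43$, and
\begin{align*}
m_{1/2}(p)&\doteq\Gamma(1+p)\Gamma(\tfrac13-p)\,\sigma(2-6p),&
m_2(p)&\doteq\Gamma(1+p)\Gamma(\tfrac43-p),\\
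m_1(p)&\doteq\Gamma(1+p)\Gamma(\tfrac23-p)\frac{\sigma(2-6p)\sigma(4-6p)}{\sin\pi(\frac13-p)},&
m_3(p)&\doteq\frac{p(p-1)}{\sigma(6p)\sigma(6p-6)},
\end{align*}
while $m_{5/2}(p)\doteq m_2(p)m_{1/2}(p-\frac43)$.
\end{lemma}
\begin{proof}
From \eqref{e:lengths} we get $m_2$ on $(-1,\frac43)$, and $m_{3/2}(p)\doteq p/\sigma(6p)$ on $(-\frac43,\frac43)$. Theorem~\ref{t:AHS} and Tonelli's theorem give
\begin{equation}\label{e:comp}
m_{W+W'}(p)\doteq m_W(p)\,m_{W'}(p-\tfrac{2W}3).
\end{equation}
The choices $(W,W')=(\frac12,\frac32)$ and $(\frac32,\frac12)$ show that $m_{1/2}$ is finite on $(-1,\frac43)$ and on $(-2,\frac13)$. The first choice gives the formula, which extends to $(-2,\frac43)$ by analyticity. The remaining claims follow from \eqref{e:comp}.
\end{proof}

Let $M$ be a measure on surfaces with two distinguished boundary arcs, of lengths $L$ and $L'$. Call $(p,p')$ \emph{balanced} for $M$ if the law of $(L,L')$ under $L^p(L')^{p'}M$ is invariant under dilations. In that case put
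\[
\langle M\rangle(p,p')=M\bigl[L^p(L')^{p'};\ 1\le L'\le e\bigr]\in[0,\infty].
\]
By dilation invariance and Tonelli's theorem, the constraint may equally be placed on $L$.

Adding a constant to the field preserves the cross-ratio. So by \eqref{e:lengths}, the pair $(s-\frac56,-s-\frac56)$ is balanced for $f(X)\QD_4$, and we recover \eqref{e:bracket}. Also by \eqref{e:lengths}, two sides of $\QD_4$ have density $\doteq(\ell+\ell')^{-1/3}$, and two sides of $\QD_3$ have density $\doteq(\ell+\ell')^{-4/3}$. Hence for $|s|<\frac16$,
\begin{equation}\label{e:base}
\langle1\rangle(s)\doteq\Gamma(\tfrac16\pm s),\qquad\langle\QD_3\rangle(s-\tfrac12,-s-\tfrac16)\doteq\Gamma(\tfrac12+s)\Gamma(\tfrac56-s).
\end{equation}

We use three operations on the first arc. The same statements hold for the second.

\begin{lemma}\label{l:moves}
Let $\chi(p)=\Gamma(-p-\frac13)/\Gamma(-p)$. In each case below, if the pair on the right is balanced, then so is the pair on the left.
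\begin{enumerate}
\item Let $M'$ be obtained by welding $\cM(W)$ to the arc, the free side of $\cM(W)$ being the new arc. Then $\langle M'\rangle(p,p')=m_W(p)\langle M\rangle(p-\frac{2W}3,p')$.
\item Let $M'$ be obtained by attaching a sample of $\cM(1)$ at an endpoint of the arc, and extending the arc by one side of this chain. Then $\langle M'\rangle(p,p')\doteq\chi(p)\langle M\rangle(p+\frac13,p')$ for $p<-\frac13$.
\item Let $M'$ be obtained by adding a typical point on the arc and keeping a prescribed one of the two subarcs. Then $\langle M'\rangle(p,p')=(p+1)^{-1}\langle M\rangle(p+1,p')$ for $p>-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given the old length $t$, the $p$-th power of the new length integrates to $m_W(p)t^{p-2W/3}$, to $\int_0^\infty(t+u)^pu^{-2/3}\rd u\doteq\chi(p)t^{p+1/3}$, and to $t^{p+1}/(p+1)$, respectively.
\end{proof}

\section{The KPZ relation for rectangles}\label{s:proofkpz}

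\subsection{From boundary lengths to the conformal radius: proof of Theorem~\ref{t:kpz}(i)}
Apply Theorem~\ref{t:ASY} with $W=2$, $W_1=W_2=3$ and $W_3=\frac32+3s$. Then $\alpha=(36s^2-1)/48$, which also equals $1-\Delta_\beta$ for the insertion $\beta$ at the third vertex $z$. Call the endpoints of the curve $c$ and $d$. Add two ordered typical points $a,b$ on the free side of the weight $2$ disk. This disk becomes a sample of $\QD_4$, and we weight by $f(X)$, where $X$ is its cross-ratio. We integrate $L^{s-5/6}1_{1\le L\le e}$ against both descriptions of the resulting measure.

In the first description, $f(X)\QD_4$ is welded along $[cd]$ to $\QT(3,3,W_3)$. By \eqref{e:side}, the welded side of the triangle has law $Ct^{-s-5/6}\rd t$. So the integral is a positive multiple of $\langle f\rangle(s)$.

In the second description, we have a quantum polygon with insertions $\gamma$ at $a,b$, insertion $\beta$ at $z$, and insertions $0$ at the weight $5$ vertices $c,d$. Its partition function is $|d-c|^{\alpha-2}|z-c|^{-\alpha}|z-d|^{-\alpha}$. The curve has law $\SLE^{c,d}$, weighted by $f(X)\psi'(1)^\alpha$.

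Fix $a,b$ and $z=0$, and integrate over $c,d$. Since $\psi'(1)=r|c||d|/|d-c|$, the field and the curve have law proportional to
\[
\LF^{(\gamma,a),(\gamma,b),(\beta,0)}\times f(X)r^\alpha\nu_{a,b}.
\]
By \eqref{e:side}, $L$ has law $C\ell^{-s-1/6}\rd\ell$ under the first factor. So the integral is a positive multiple of $\nu_{a,b}[f(X)r^\alpha]$. All the constants are finite and independent of $f$. \qed

\subsection{From the conformal radius to the cross-ratio: proof of Theorem~\ref{t:kpz}(ii)}
By reflection, $\Psi=\Psi_\eta$ extends to a conformal map onto $\R\times(-\pi,\pi)$. Koebe's theorem gives $r^{-1}\le\operatorname{dist}(0,\eta)\le4r^{-1}$. Write
\[
\Psi(w)=r\,(w+u_1w^2+u_2w^3+\cdots).
\]
On $\{r\le R\}$ each $u_k$ is bounded. Give $r$ degree $1$ and $u_k$ degree $k$. Let $\mathcal P_m$ be the finite-dimensional space of polynomials in these variables that are homogeneous of degree $m$. Let $\mathcal V_m$ be the span of the functions $F(\log r)P$ with $F\in C_c^\infty(\R)$ and $P\in\mathcal P_m$.

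The exponent in \eqref{e:kpz} is negative, so $|f(X)|\nu_{a,b}$ is finite on $\{r\le R\}$. Call $G\in\mathcal V_m$ \emph{null} if $\nu_{a,b}[f(X)G]=0$ for all $b<0<a$. By \eqref{e:kpz} and uniqueness of Laplace transforms, every $F(\log r)$ is null. We will show that every element of every $\mathcal V_m$ is null.

\begin{lemma}\label{l:ward}
For $n\ge1$ there are linear maps $\mathcal D_n:\mathcal V_m\to\mathcal V_{m+n}$ that preserve null functions and have the form
\[
\mathcal D_n\bigl(F(\log r)P\bigr)=F'(\log r)\,v_nP+F(\log r)\,\mathcal E_nP .
\]
Here $\mathcal E_n:\mathcal P_m\to\mathcal P_{m+n}$ is linear, and $v_n\in\mathcal P_n$ is a nonzero multiple of $u_n$ plus a polynomial in $r,u_1,\dots,u_{n-1}$.
\end{lemma}
\begin{proof}
Let $G$ be null and supported on $\{r\le1/\delta\}$. If $\min(a,|b|)<\delta$, then $\nu_{a,b}$ does not charge this set, so we may assume $a,|b|\ge\delta$.

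For $n=1$, translation invariance of $\nu$ gives $\nu_{a,b}[f(X)G(\eta-t)]=0$ for small $t$. Since $\Psi_{\eta-t}(w)=\Psi(w+t)-\Psi(t)$, differentiating at $t=0$ defines $\mathcal D_1$, with $v_1=2u_1$.

For $n\ge2$, fix a real $y$ with $|y|<\delta/10$. The map $\varphi_t(w)=y+\sqrt{(w-y)^2+4t}$ removes the slit $A_t=[y,y+2i\sqrt t]$ and moves points by $O(\sqrt t)$. For small $t$, every arc in the support of $G$ is the image of an arc that encloses $A_t$ and stays at distance at least $\delta/2$ from $0$. On the unbounded side of such an arc $\varphi_t$ is conformal, so it preserves $X$. Lemma~\ref{l:restr} therefore gives
\begin{equation}\label{e:ward}
0=\nu_{\varphi_t(a),\varphi_t(b)}[f(X)G]=\nu_{a,b}\bigl[f(X)\,G(\varphi_t(\eta))\,R_t\bigr],\qquad R_t=\Theta(\eta,A_t)^{1/6}e^{c_0\Lambda(\eta,A_t)}.
\end{equation}

Let $\Psi_t=\Psi_{\varphi_t(\eta)}$. The Loewner equation in the strip reads
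\begin{equation}\label{e:loewner}
\partial_t\Psi_t(w)=K_t(w,y)-K_t(0,y),\qquad K_t(w,y)=\Psi_t'(y)^2\coth\frac{\Psi_t(w)-\Psi_t(y)}2-\frac{2\Psi_t'(w)}{w-y}.
\end{equation}
The poles at $w=y$ cancel, so $K_t$ is analytic near $(0,0)$. The Loewner equation also gives $\partial_t\log\Theta(\eta,A_t)=-2\Psi_t'(y)^2$. By the bubble decomposition of the Brownian loop measure \cite{LW}, $\partial_t\Lambda(\eta,A_t)$ is a constant multiple of the Schwarzian derivative $S(e^{\Psi_t})(y)=S\Psi_t(y)-\frac12\Psi_t'(y)^2$. Hence, for absolute constants $c_1,c_2$,
\begin{equation}\label{e:R}
\partial_t\log R_t=c_1S\Psi_t(y)+c_2\Psi_t'(y)^2 .
\end{equation}

By the distortion theorem, the right sides of \eqref{e:loewner} and \eqref{e:R} are bounded for complex $|w|,|y|\le\delta/10$, uniformly over the arcs that contribute. These arcs have finite $|f(X)|\nu_{a,b}$-mass. We may thus differentiate \eqref{e:ward} at $t=0$, and expand in powers of $y$, under the integral. The same bounds justify the case $n=1$.

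Let $\mathcal D_nG$ be the coefficient of $y^{n-2}$ in $\partial_t|_{t=0}\,G(\varphi_t(\eta))R_t$. It is null. The coefficient of $y^{n-2}w^{k+1}$ in $K_0/r$ lies in $\mathcal P_{n+k}$, and the coefficient of $y^{n-2}$ in \eqref{e:R} at $t=0$ lies in $\mathcal P_n$. So $\mathcal D_n$ has the stated form, with $v_n$ the coefficient of $y^{n-2}$ in
\[
\partial_t|_{t=0}\log\Psi_t'(0)=-\frac{\Psi'(y)^2}{2\sinh^2(\Psi(y)/2)}+\frac2{y^2}+\frac{4u_1}y .
\]
This coefficient is $-4nu_n$ plus a polynomial in $r,u_1,\dots,u_{n-1}$.
\end{proof}

Fix $m$ and $a,b$. For $P\in\mathcal P_m$, let $\mu_P$ be the pushforward of $f(X)P\,\nu_{a,b}$ under $\log r$. It is a locally finite signed measure. It vanishes near $-\infty$, because $r\ge1/a$.

By Lemma~\ref{l:ward}, the monomials $P=r^jv_{n_1}\cdots v_{n_k}$ with $j+\sum n_i=m$ form a basis of $\mathcal P_m$. For each of them, the function
\[
\mathcal D_{n_1}\cdots\mathcal D_{n_k}\bigl(F(\log r)r^j\bigr)=F^{(k)}(\log r)P+\sum_{i<k}F^{(i)}(\log r)P_i
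\]
is null, where the $P_i\in\mathcal P_m$ do not depend on $F$. So the vector $\mu=(\mu_P)$ indexed by this basis solves a square system $B(\partial)\mu=0$, with constant coefficients, in the sense of distributions.

In each row of the polynomial matrix $B$, the diagonal entry has strictly larger degree than the others. Hence $\det B$ is a nonzero polynomial. Multiplying by the adjugate matrix gives $\det B(\partial)\mu_P=0$. Thus $\mu_P$ is an exponential polynomial. It vanishes near $-\infty$, so it is zero.

All elements of all $\mathcal V_m$ are therefore null. The $u_k$ are bounded on $\{r\le R\}$, and $(r,u_1,u_2,\dots)$ determines $\eta$. By the monotone class theorem, $f(X)\nu_{a,b}=0$. Applying \eqref{e:kpz} to $|f|$ gives $\langle|f|\rangle=0$, so $f=0$ almost everywhere. \qed

\section{The quantum partition function of the crossing event}\label{s:cross}

\begin{proposition}\label{p:cross}
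For $|s|<\frac16$ we have $\langle1-\Pi\rangle(s)\doteq\Gamma(\frac16\pm s)\,D_+/\cos^2\pi s$.
\end{proposition}

We begin with a first passage computation. Let $(O_\tau,I_\tau)$ be the subordinator that records the two boundary lengths of the beads of $\cM(\frac12)$. We call them the outer and inner lengths. Let $T_\ell$ be the value of $I$ when $O$ first exceeds $\ell$.

\begin{lemma}\label{l:passage}
For $|s|<\frac16$ and $p=s-\frac76$,
\[
\int_0^\infty\ell^p\,\mathbb P[T_\ell\in\rd t]\,\rd\ell\doteq\Gamma(\tfrac12\pm s)\,\sigma(3-6s)\,t^p\,\rd t .
\]
\end{lemma}
\begin{proof}
By scaling, the left side is $A(p)t^p\rd t$ for some $A(p)\in(0,\infty]$. Let $\Phi(\lambda,\lambda')$ be the Laplace exponent of $(O,I)$. The Laplace transform of $k_{1/2}$ is a multiple of $1/\Phi$. The compensation formula gives
\[
\int_0^\infty e^{-\lambda\ell}\,\E[e^{-T_\ell}]\,\rd\ell=\frac{\Phi(\lambda,1)-\Phi(0,1)}{\lambda\Phi(\lambda,1)},
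\quad\text{so}\quad
\int_0^\infty e^{-\lambda\ell}\,\E[1-e^{-T_\ell}]\,\rd\ell\doteq\frac1{\lambda\Phi(\lambda,1)} .
\]
Integrate the second identity against $\lambda^{-p-1}\rd\lambda/\Gamma(-p)$. Since $-\frac43<p<-1$, we obtain
\[
A(p)\frac{\Gamma(p+2)}{-p-1}\doteq\frac1{-p-1}\iint\ell^{p+1}e^{-t}k_{1/2}(\ell,t)\,\rd\ell\,\rd t=\frac{m_{1/2}(p+1)\Gamma(p+\frac53)}{-p-1}.
\]
Lemma~\ref{l:m} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cross}]
By Theorem~\ref{t:AHS}, welding two samples of $\cM(\frac12)$ gives $\cM(1)$ with an $\SLE(-\frac32;-\frac32)$ in each bead. Add a typical point $b$ on the left boundary and a typical point $d$ on the right boundary. Let $a$ and $c$ be the first and last points of the bead containing $b$. Let $E$ be the event that $d$ lies in this bead and the curve hits $[bc]$ before $[cd]$.

Let $\widetilde L$ be the length of the left boundary from the start of the whole chain to $b$, and $L'$ the length of $[cd]$. We compute the transform of $(\widetilde L,L')$ on $E$, at the exponents $(s-\frac76,-s-\frac56)$, in two ways. In both, the part of the chain after $c$ is an independent sample of $\cM(1)$, and we cancel this factor.

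\emph{First description.} The beads have intensity $\cM(2)$. By the Palm formula and \eqref{e:BDH}, the marked bead has law $(1-\Pi(X))\QD_4$ on $E$, and the part before $a$ is an independent sample of $\cM(1)$. By Lemma~\ref{l:moves}(2), the transform is a multiple of
\begin{equation}\label{e:first}
\chi(s-\tfrac76)\,\langle1-\Pi\rangle(s)=\frac{\Gamma(\frac56-s)}{\Gamma(\frac76-s)}\,\langle1-\Pi\rangle(s).
\end{equation}

\emph{Second description.} Let $y$ be the last point of the bead of the left copy of $\cM(\frac12)$ that contains $b$. This is where the curve first hits $[bc]$. Cut the left disk at $y$. The length $\widetilde L$ is sampled from Lebesgue measure, and given $\widetilde L=\ell$ the inner length $t$ before $y$ has the law of $T_\ell$. The part after $y$ is an independent sample of $\cM(\frac12)$.

The welding integrates over the inner lengths before and after $y$. So $y$ is a typical point on the inner side of the right disk, which makes that disk a sample of $\QT(\frac12,2,\frac12)$. Weld to it the part of the left disk after $y$. By the last assertion of Theorem~\ref{t:ASY}, the result is a multiple of $\QT(1,\frac52,\frac12)$.

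Let $w$ be the first point of the bead of the right disk containing $y$. The triangle has three independent parts:
\begin{itemize}
\item the right disk before $w$, with law $\cM(\frac12)$;
\item the core, with vertices $c,y,w$ of weights $2,\frac52,\frac52$;
\item the chain after $c$, with law $\cM(1)$.
\end{itemize}
The core is a sample of $\cM(\frac52)$ with endpoints $y,w$ and a typical point $c$ on its outer side. The point $w$ is the last visit of the curve to the right boundary before $y$. Hence $E$ occurs exactly when $d$ lies on the core between $w$ and $c$.

Let $u$ be the length of the curve from $w$ to $y$. The right disk before $w$ has inner length $t-u$, with density $\doteq(t-u)^{-1/3}$. By Lemma~\ref{l:passage}, integrating $\widetilde L^{s-7/6}$ over the left disk before $y$ and the right disk before $w$ gives a multiple of
\begin{equation}\label{e:past}
\Gamma(\tfrac12\pm s)\sigma(3-6s)\int_u^\infty t^{s-7/6}(t-u)^{-1/3}\rd t\doteq\Gamma(\tfrac12\pm s)\sigma(3-6s)\frac{\Gamma(\frac12-s)}{\Gamma(\frac76-s)}\,u^{s-1/2}.
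\end{equation}
The points $c,d$ are two ordered typical points on the outer side of the core. Integrating $(L')^{-s-5/6}$ over the core, at fixed $u$, gives
\begin{equation}\label{e:future}
\frac{m_{5/2}(\frac76-s)}{(\frac16-s)(\frac76-s)}\,u^{-s-1/2}\doteq\Gamma(\tfrac16\pm s)\Gamma(\tfrac56-s)\Gamma(\tfrac12+s)\,\sigma(3+6s)\,u^{-s-1/2}.
\end{equation}
The powers of $u$ multiply to $u^{-1}$. By dilation invariance we may replace the constraint $1\le L'\le e$ by $1\le u\le e$. So the transform is a multiple of the product of the coefficients in \eqref{e:past} and \eqref{e:future}. Comparing with \eqref{e:first},
\[
\langle1-\Pi\rangle(s)\doteq\Gamma(\tfrac16\pm s)\,\Gamma(\tfrac12\pm s)^2\,\sigma(3\pm6s).
\]
Now apply \eqref{e:trig}.
\end{proof}

\section{Coulomb gas polygons and the crossing formula}\label{s:cg}

\subsection{Conformal welding of Coulomb gas polygons}
To an integer \emph{charge} $q$ we associate
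\[
h(q)=\frac{q(q-1)}{12},\qquad\beta(q)=\frac{3+\min(q,1-q)}{\sqrt3}.
\]
Then $\beta(q)<Q$ and $\Delta_{\beta(q)}=1-h(q)$. The corresponding vertex weight is $\max(2-q,1+q)$. The charges $0$ and $1$ have insertion $\gamma$. The charges $-3$ and $4$ have insertion $0$.

For integers $q=(q_1,\dots,q_n)$ with sum $1$, the function
\[
Z_q(x)=\prod_{i<j}|x_i-x_j|^{q_iq_j/6}
\]
is M\"obius covariant with weights $h(q_i)$. If a point is at $\infty$, the factors involving it are omitted. Let $\CG(q)$ be the quantum polygon with insertions $\beta(q_i)$ and partition function $Z_q$. Inserting a charge $0$ adds a typical point. In particular $\CG(1,0,\dots,0)\doteq\QD_n$.

\begin{proposition}\label{p:weld}
Let $n\ge3$, let $W$ be a positive integer, and put $S_j=q_1+\dots+q_j$. Assume
\begin{equation}\label{e:hyp}
S_1\le1,\qquad S_{n-1}\le1,\qquad S_j\le0\quad\text{for }2\le j\le n-2.
\end{equation}
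Take a sample of $\CG(q)$. Attach an independent $\cM(1)$ at $x_1$ if $q_1=1$, and one at $x_n$ if $q_n=0$. Weld $\cM(W)$ to the side between $x_n$ and $x_1$, extended by these chains. After forgetting the interface, the result is a multiple of $\CG(q')$, where
\[
q'=(q_1-W,\,q_2,\dots,q_{n-1},\,q_n+W).
\]
\end{proposition}
\begin{proof}
Put $\bar q=q_2+\dots+q_{n-1}$. By \eqref{e:hyp}, $q_1\le1$ and $q_n\ge0$. Apply Theorem~\ref{t:ASY} with
\[
W_1=1+q_n,\qquad W_2=2-q_1,\qquad W_3=\max(2-q_2,1+q_2).
\]
The triangle $\QT(W_1,W_2,W_3)$ has exactly the chains in the statement, and its core has insertions $\beta(q_n),\beta(q_1),\beta(q_2)$. The welded triangle has no chains. Its insertions at $\infty,0,1$ are $\beta(q_n'),\beta(q_1'),\beta(q_2)$. Since $W_1-W_2=-\bar q$ and $\alpha=h(q_2)-h(\bar q)$, the interface has law
\[
\psi'(1)^{h(q_2)-h(\bar q)}\,\mathsf P,\qquad\mathsf P=\SLE(W-2;-q_1,-\bar q).
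\]
The core of the original triangle is $D$, and $\psi$ embeds it with $x_1,x_2,x_n$ at $0,1,\infty$.

We now perform three operations on both sides of this identity. First, add ordered typical points $x_3,\dots,x_{n-1}$ on the side of the core from $x_2$ to $x_n$. Second, change their insertions from $\gamma$ to $\beta(q_j)$ as in \eqref{e:girsanov}. Third, multiply by $Z_q(0,\psi(x_2),\dots,\psi(x_{n-1}),\infty)$, which is a function of the marked core.

The core becomes a sample of $\CG(q)$, so one side of the identity is the welding in the statement. On the other side, the points $1=x_2<x_3<\dots<x_{n-1}$ are sampled from Lebesgue measure, and the field is a Liouville field with insertions $\beta(q'_j)$. Given the points, the curve is independent of the field, with law
\begin{equation}\label{e:curve}
1_{\{x_2,\dots,x_{n-1}\in\partial D\}}\;\psi'(1)^{-h(\bar q)}\prod_{j=2}^{n-1}\psi'(x_j)^{h(q_j)}\;Z_q(0,\psi(x_2),\dots,\psi(x_{n-1}),\infty)\;\mathsf P .
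\end{equation}
By Lemma~\ref{l:split}, the total mass of \eqref{e:curve} is $Z_{q'}(0,x_2,\dots,x_{n-1},\infty)$. This proves the claim.
\end{proof}

\subsection{The boundary lengths of two Coulomb gas rectangles}
Let $f_i(x)=F_i(1-x)$ for $i=1,2$.

\begin{proposition}\label{p:cg}
For $|s|<\frac16$ we have
\[
\langle f_1\rangle(s)\doteq\Gamma(\tfrac16\pm s)\frac{D_-}{\cos^2\pi s},\qquad\langle f_2\rangle(s)\doteq\Gamma(\tfrac16\pm s)\frac1{\cos^2\pi s}.
\]
\end{proposition}

\begin{proof}
\emph{Notation.} We display the charges of a polygon in two rows, the top and the bottom, each read from left to right. The length $L$ is that of the left side, which joins the first entries of the rows. The length $L'$ is that of the right side, which joins the last entries. For a rectangle, $a,b,c,d$ are the bottom left, top left, top right and bottom right corners.

The field does not depend on the positions of the charges $-3$ and $4$, so forgetting these vertices integrates $Z_q$ over their positions. Place $(b,c,d,a)$ at $(0,1-X,1,\infty)$, and write $1/t_j$ for the positions of the charges $-3$. Comparing with \eqref{e:F1}, in Euler's integral form, and with \eqref{e:F2}, we find
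\begin{equation}\label{e:ident}
\ar{1,\,1}{1,-3,1}\doteq f_1(X)\QD_4,\qquad\ar{1,\,4,\,0}{1,-3,-3,1}\doteq f_2(X)\QD_4 .
\end{equation}

We apply Proposition~\ref{p:weld} on the left or right side, always with $x_1$ at the bottom and $x_n$ at the top. Denote these moves by $\mathsf L_W$ and $\mathsf R_W$. Each lowers the bottom charge by $W$ and raises the top charge by $W$. One chain is attached if the bottom charge was $1$, and one if the top charge was $0$. The symbol $\bullet$ denotes adding a charge $0$ at the end of a row, which is operation (3) of Lemma~\ref{l:moves}.

\emph{Four sequences of moves.} We use
\begin{gather}
\ar{1,\,1}{1,-3,1}\xrightarrow{\mathsf L_1}\ar{2,\,1}{0,-3,1}\xrightarrow{\mathsf R_1}\ar{2,\,2}{0,-3,0},\label{e:a}\\
\ar{0,\,1}{0}\xrightarrow{\mathsf L_2}\ar{2,\,1}{-2}\xrightarrow{\mathsf R_1}\ar{2,\,2}{-3}\xrightarrow{\bullet\,\bullet}\ar{2,\,2}{0,-3,0},\label{e:b}\\
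\ar{1,\,4,\,0}{1,-3,-3,1}\xrightarrow{\mathsf R_1}\ar{1,\,4,\,1}{1,-3,-3,0}\xrightarrow{\mathsf L_1}\ar{2,\,4,\,1}{0,-3,-3,0},\label{e:c}\\
\begin{gathered}
\ar{0,\,1}{0,\,0}\xrightarrow{\mathsf L_3}\ar{3,\,1}{-3,0}\xrightarrow{\bullet}\ar{3,\,1}{0,-3,0}\xrightarrow{\mathsf L_1}\ar{4,\,1}{-1,-3,0}\\
\xrightarrow{\bullet}\ar{0,\,4,\,1}{-1,-3,0}\xrightarrow{\mathsf L_2}\ar{2,\,4,\,1}{-3,-3,0}\xrightarrow{\bullet}\ar{2,\,4,\,1}{0,-3,-3,0}.
\end{gathered}\label{e:d}
\end{gather}
The partial sums $(S_1,\dots,S_{n-1})$ for the nine weldings are as follows, and all satisfy \eqref{e:hyp}.
\[
\begin{array}{ll}
\text{In \eqref{e:a}:}&(1,-2,-1,0),\quad(1,-2,-2,0).\\
\text{In \eqref{e:b}:}&(0,1),\quad(-2,0).\\
\text{In \eqref{e:c}:}&(1,-2,-5,-4,-3,1),\quad(1,-2,-5,-5,-4,0).\\
\text{In \eqref{e:d}:}&(0,0,1),\quad(0,-3,-3,-2),\quad(-1,-4,-4,-3,1).
\end{array}
\]

\emph{The multipliers.} By Lemma~\ref{l:m}, the following functions are positive and finite for $|s|<\frac16$:
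\begin{align*}
g_1(s)&:=m_1(s-\tfrac12)\chi(s-\tfrac76)\doteq\Gamma(\tfrac12+s)\Gamma(\tfrac56-s)\frac{\sigma(1+6s)\sigma(3+6s)}{\sin\pi(\frac16+s)},\\
g_2(s)&:=\frac{m_2(s+\frac12)\chi(s-\frac56)}{s+\frac12}\doteq\Gamma(\tfrac12\pm s),\\
g_3(s)&:=\frac{m_1(s+\frac12)}{s+\frac12}\doteq\Gamma(\tfrac12+s)\Gamma(\tfrac16-s)\frac{\sigma(1\pm6s)}{\sin\pi(\frac16+s)},\\
g_4(s)&:=m_1(s-\tfrac56)\chi(s-\tfrac32)\chi(s-\tfrac76)\doteq\frac{\sigma(1\pm6s)}{\sin\pi(\frac16\pm s)},\\
g_5(s)&:=\frac{m_3(s+\frac56)\chi(s-\frac76)}{s+\frac56}\doteq\frac{\Gamma(\frac56-s)}{\Gamma(\frac16-s)\,\sigma(1-6s)\sigma(3-6s)}.
\end{align*}

\emph{The function $f_1$.} Sequences \eqref{e:a} and \eqref{e:b} end at the same polygon. Evaluate its transform at $(s-\frac12,-s-\frac12)$ along each sequence, using Lemma~\ref{l:moves}, \eqref{e:base} and \eqref{e:ident}. This gives
\begin{align*}
g_1(s)g_1(-s)\langle f_1\rangle(s)&\doteq g_2(s)\,g_3(-s)\,\Gamma(\tfrac12+s)\Gamma(\tfrac56-s)\\
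&\doteq\Gamma(\tfrac12\pm s)^2\frac{\sigma(1\pm6s)}{\sin\pi(\frac16\pm s)}.
\end{align*}
In particular $\langle f_1\rangle(s)$ is finite, and
\[
\langle f_1\rangle(s)\doteq\frac{\Gamma(\frac12\pm s)}{\Gamma(\frac56\pm s)\,\sigma(3\pm6s)}.
\]
Since $1/\Gamma(\frac56\pm s)\doteq\Gamma(\frac16\pm s)\sin\pi(\frac16\pm s)$, the first claim follows from \eqref{e:trig}.

\emph{The function $f_2$.} Sequences \eqref{e:c} and \eqref{e:d} also end at the same polygon. Evaluating its transform at $(s-\frac12,-s-\frac56)$ gives
\[
g_1(s)g_4(-s)\langle f_2\rangle(s)\doteq g_2(s)g_3(s)g_5(s)\langle1\rangle(s).
\]
We have $g_3g_5\doteq g_1/\sigma(3\pm6s)$. By \eqref{e:trig}, $g_4(-s)\doteq\cos(\pi s)/D_+$ and $g_2(s)\doteq1/\cos\pi s$. Hence $\langle f_2\rangle(s)\doteq\langle1\rangle(s)/\cos^2\pi s$, which is the second claim.
\end{proof}

\subsection{Comparing the boundary lengths: proof of Theorem~\ref{t:main}}\label{s:end}
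We first record three properties of \eqref{e:BDH}. The function $\Pi$ is nondecreasing, as one sees by moving $b$. The reflection symmetry of the curve gives $\Pi(x)+\Pi(1-x)=1$. Finally $\Pi(0+)=0$, because the curve hits both sides of the boundary immediately.

Since $D_+=D_-+\sqrt2$, Propositions~\ref{p:cross} and~\ref{p:cg} provide constants $A,B>0$ such that $f=1-\Pi-Af_1-Bf_2$ satisfies $\langle f\rangle=0$ and $\langle|f|\rangle<\infty$ on $(-\frac16,\frac16)$. By Theorem~\ref{t:kpz}(ii) and the symmetry of $\Pi$,
\begin{equation}\label{e:AB}
\Pi=AF_1+BF_2
\end{equation}
almost everywhere. The left side is monotone and the right side is continuous, so \eqref{e:AB} holds everywhere.

To find $A$ and $B$, put $z=1-\epsilon$ and let $\epsilon\to0$. The logarithmic singularity of the elliptic integral gives $F_1(z)\sim\pi^{-1}\epsilon^{1/6}\log\frac1\epsilon$. With $u_j=1-t_j$, the double integral in \eqref{e:F2} equals
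\[
2\int_0^1\frac{\rd u_2}{(\epsilon+zu_2)^2\sqrt{u_2(1-u_2)}}\int_0^{u_2}\frac{(u_2-u_1)^{3/2}\,\rd u_1}{(\epsilon+zu_1)^2\sqrt{u_1(1-u_1)}}.
\]
The inner integral is $O(u_2^{3/2}\epsilon^{-3/2})$ uniformly. It is asymptotic to $\frac\pi2u_2^{3/2}\epsilon^{-3/2}$ as $u_2/\epsilon\to\infty$, because $\int_0^\infty v^{-1/2}(1+v)^{-2}\rd v=\frac\pi2$. So the double integral is asymptotic to $\pi\epsilon^{-3/2}\log\frac1\epsilon$. It follows that $F_2(1)<\infty$ and
\[
F_2(1)-F_2(1-\epsilon)\sim\tfrac6\pi\,\epsilon^{1/6}\log\tfrac1\epsilon .
\]

Since $\Pi(1-)=1$, we get $B=1/F_2(1)$. Then
\[
\Pi(\epsilon)=1-\Pi(1-\epsilon)=\bigl(6B-A+o(1)\bigr)\,\pi^{-1}\epsilon^{1/6}\log\tfrac1\epsilon .
\]
But \eqref{e:AB} at $x=\epsilon$ shows that $\Pi(\epsilon)=O(\epsilon^{1/6})$. Hence $A=6B$. \qed

\appendix
\section{Background on changes of measure for SLE}\label{s:app}

Let $\eta$ be a simple curve from $0$ to $\infty$ in $\overline\HH$ that avoids $1$, with Loewner maps $g_t$ and driving function $U_t$. Let $V_t^-\le U_t\le V_t$ be the images of the leftmost and rightmost points of $\eta[0,t]\cap\R$. Let $T\in(0,\infty]$ be the time at which $1$ is swallowed, and let $D,\psi$ be as in Section~\ref{s:prelim}.

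\begin{lemma}\label{l:limit}
Let $\iota_t(w)=(w-V_t)/(g_t(1)-V_t)$. As $t\uparrow T$, the maps $\iota_t\circ g_t$ converge to $\psi$, with their derivatives, locally uniformly on the union of $D$ and the open real interval of $\partial D$ containing $1$. Moreover $\iota_t(U_t)\to-\infty$.
\end{lemma}
\begin{proof}
For $t$ close to $T$, the point $e_t=\psi(\eta(t))$ is negative, and $e_t\to-\infty$. By reflection, $\iota_t\circ g_t\circ\psi^{-1}$ extends to a univalent map on $\mathbb C\setminus(-\infty,e_t]$ that fixes $0$ and $1$. These maps form a normal family. Every limit is an entire univalent map fixing $0$ and $1$, hence the identity. Finally, $\iota_t(U_t)$ lies to the left of the image of $(e_t,0]$.
\end{proof}

We use the following consequence of the Lebesgue decomposition. Suppose a probability measure $\mathsf P'$ has local density $N_t/N_0$ with respect to $\mathsf P$ before a time $\tau$. Suppose $E$ is an event determined at time $\tau$, that $\mathsf P'(E)=1$, and that $N_t$ has a finite limit $N_\tau$ on $E$. Then $\mathsf P'=1_E(N_\tau/N_0)\mathsf P$ up to time $\tau$.

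\begin{lemma}\label{l:split}
Under the hypotheses of Proposition~\ref{p:weld}, the measure \eqref{e:curve} has total mass $Z_{q'}(0,x_2,\dots,x_{n-1},\infty)$.
\end{lemma}
\begin{proof}
Let $\mathsf P'$ be $\SLE_3$ with a force point of weight $W-2$ at $0^-$, and force points of weights $-q_1,\dots,-q_{n-1}$ at $0^+,x_2,\dots,x_{n-1}$. By \eqref{e:hyp}, all partial sums of the weights exceed $-2$, and those for the intervals between $x_2$ and $x_{n-1}$ are nonnegative. By \cite{MS}, the curve is simple, reaches $\infty$ and avoids $[x_2,x_{n-1}]$. So the event $E=\{x_2,\dots,x_{n-1}\in\partial D\}$ has $\mathsf P'$-probability one.

Put $X_j=g_t(x_j)$, and let $(Y_k,\omega_k)_{k\le3}$ be the pairs $(V_t^-,2-W)$, $(U_t,-2)$ and $(V_t,q_1)$. By \cite{SW}, the density of $\mathsf P'$ with respect to $\mathsf P$ before $T$ is $N_t/N_0$, where
\[
N_t=\frac{\prod_jg_t'(x_j)^{h(q_j)}}{g_t'(1)^{h(\bar q)}}\prod_{i<j}(X_j-X_i)^{q_iq_j/6}\prod_{j,k}\Bigl(\frac{X_j-Y_k}{X_2-Y_k}\Bigr)^{q_j\omega_k/6}
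\]
and $i,j$ range over $2,\dots,n-1$. Since $\sum\omega_k=q_1'$, we have $N_0=Z_{q'}(0,x_2,\dots,x_{n-1},\infty)$.

The identity $h(q+\tilde q)=h(q)+h(\tilde q)+q\tilde q/6$ shows that $N_t$ is unchanged if $\iota_t$ is applied to $g_t$ and to the $Y_k$. By Lemma~\ref{l:limit}, on $E$ the factors involving $V_t^-$ and $U_t$ tend to $1$, and $N_t$ tends to the density in \eqref{e:curve}. After time $T$ the force points have merged, so the two curves evolve in the same way. Hence \eqref{e:curve} equals $N_0\mathsf P'$.
\end{proof}

Let $A$ be a slit enclosed by an arc $\eta$ from $c$ to $d$, and let $\varphi:\HH\setminus A\to\HH$ be conformal with $\varphi(\infty)=\infty$. Let $\Lambda(\eta,A)$ be the Brownian loop measure of the loops in $\HH$ that meet both $\eta$ and $A$. Let $\Theta(\eta,A)$ be the probability that a Brownian excursion from $c$ to $d$ in the bounded component of $\HH\setminus\eta$ avoids $A$.

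\begin{lemma}\label{l:restr}
There is an absolute constant $c_0$ such that, on arcs enclosing $A$, the pullback of $\nu$ by $\varphi$ is $\Theta(\eta,A)^{1/6}e^{c_0\Lambda(\eta,A)}\,\nu$.
\end{lemma}
\begin{proof}
Fix $c,d$ and send them to $0,\infty$, so that $A$ is attached to the positive axis. Let $\xi_t$ be the conformal map removing $g_t(A)$, with $\xi_t(w)-w\to0$ at $\infty$. Before the curve hits $A$, the density of $\SLE_3(1)$ in $\HH\setminus A$ with respect to $\SLE_3(1)$ in $\HH$ is $N_t/N_0$, where
\[
N_t=\xi_t'(U_t)^{1/2}\,\xi_t'(V_t)^{1/6}\Bigl(\frac{\xi_t(V_t)-\xi_t(U_t)}{V_t-U_t}\Bigr)^{1/3}\exp\Bigl(-\frac1{12}\int_0^tS\xi_u(U_u)\,\rd u\Bigr).
\]
This is the restriction martingale of \cite{LSW,Dub}. Its derivation by It\^o's formula does not depend on the side on which $A$ lies.

The curve in $\HH\setminus A$ almost surely avoids $A$ and the positive axis. On that event Lemma~\ref{l:limit} applies with $T=\infty$. After rescaling by $\iota_t$, the hull $g_t(A)$ tends to $\psi(A)$, the point $V_t$ is at $0$, and $U_t\to-\infty$. So the first and third factors tend to $1$. Also $\xi_t'(V_t)$ tends to the derivative at $0$ of the map removing $\psi(A)$, which is $\Theta(\eta,A)$ by \cite{LSW}. The exponent tends to $c_0\Lambda(\eta,A)<\infty$ by \cite{LW}.

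Finally, $N_0=\xi_0'(0)$. In the original coordinates this equals
\[
\frac{\varphi'(c)\varphi'(d)(d-c)^2}{(\varphi(d)-\varphi(c))^2},
\]
which cancels the Jacobian of $(d-c)^{-2}\rd c\,\rd d$ under $\varphi$.
\end{proof}

\end{document}
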